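\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,xspace}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}{Problem}[section]
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\noindent\textit{Proof of Claim \theclaim:}}{\hfill$\lrcorner$\par\medskip}

\newcommand{\MWIS}{\textsc{MWIS}\xspace}
\newcommand{\NP}{\textsf{NP}\xspace}
\newcommand{\w}{\mathsf{w}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
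\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\title{Max Weight Independent Set in graphs with no induced thetas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theta consists of two nonadjacent vertices and three paths between them, with no further edges.
We prove that \textsc{Max Weight Independent Set} is solvable in polynomial time in graphs with no induced theta.
This class contains all claw-free graphs, all even-hole-free graphs, and all graphs with no three-path configuration.
The theorem therefore extends the classical result of Minty [JCTB 1980], and it gives a polynomial running time for several classes where bounds on the tree-independence number give a quasipolynomial one.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

In \textsc{Max Weight Independent Set} (\MWIS), the input is a graph with nonnegative weights on its vertices, and we look for a heaviest set of pairwise nonadjacent vertices.
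The problem is \NP-hard~\cite{Karp}, and Poljak~\cite{Poljak} observed that it stays hard when every edge of the input is subdivided twice.
This can be repeated, so a hereditary class on which \MWIS is tractable has to exclude long subdivisions in some way.
For a graph or a family of graphs $\cF$, we call a graph \emph{$\cF$-free} if it has no induced subgraph isomorphic to (a member of) $\cF$.

One option is to forbid what a subdivision looks like near a single branch vertex, namely a subdivision of the \emph{claw} $K_{1,3}$.
In claw-free graphs, \MWIS reduces to matching~\cite{Minty,Sbihi,NT}.
When an arbitrary fixed subdivided claw is excluded, there is a quasipolynomial-time algorithm~\cite{GLMPPR}.
The running time becomes polynomial if a biclique is also excluded as a subgraph~\cite{ACDPR} or, as Chudnovsky and Rz\k{a}\.zewski~\cite{CR} recently proved, just as an induced subgraph.
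Their algorithm alternates between deleting sets of bounded independence number and solving matching problems on extended strip decompositions.

The other option, which we study here, is to allow branch vertices but restrict how they are connected.
A \emph{theta} is a subdivision of $K_{2,3}$, that is, two nonadjacent vertices joined by three paths whose interiors are disjoint and have no edges between them.
Thetas are one of the four \emph{Truemper configurations}.
The others are \emph{pyramids} and \emph{prisms}, in which the three paths end in a triangle on one or on both sides, and \emph{wheels}, which consist of a hole (an induced cycle of length at least four) and a vertex with at least three neighbors on it.
Every theta contains a claw, and two of its paths form an even hole.
Hence theta-free graphs generalize both claw-free and even-hole-free graphs.

Many subclasses of theta-free graphs have been studied.
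Polynomial-time algorithms for \MWIS exist for (theta, wheel)-free graphs~\cite{RTV} and for (theta, pyramid, prism, turtle)-free graphs~\cite{ACDTTV}.
Under a bound on the clique number, they also exist for (theta, pyramid, prism)-free graphs~\cite{ISTD3} and for even-hole-free graphs~\cite{ISTD15}.
Polylogarithmic bounds on the tree-independence number give quasipolynomial-time algorithms for graphs with no three-path configuration~\cite{TI2,TI8}, for even-hole-free graphs~\cite{TI4}, and for (theta, pyramid)-free graphs excluding the line graphs of subdivisions of a fixed wall~\cite{TI6}.
A polynomial-time algorithm for even-hole-free graphs is listed as a prominent open problem in~\cite{TI9}.
We show that excluding thetas alone is enough.

\begin{theorem}\label{thm:main}
There is a polynomial-time algorithm which, given a theta-free graph $G$ and weights $\w\colon V(G)\to\mathbb{Q}_{\geq0}$, finds an independent set of maximum weight.
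\end{theorem}

In particular, \MWIS is polynomial-time solvable in all the classes of the previous paragraph.
A graph in which every edge has been subdivided twice has no triangle and no two adjacent vertices of degree at least three, so it has no pyramid, prism, or wheel.
Together with Poljak's observation, this gives a dichotomy.

\begin{corollary}
Let $\cF$ be the union of some of the four families of Truemper configurations.
In $\cF$-free graphs, \MWIS is polynomial-time solvable if $\cF$ includes the thetas, and \NP-hard otherwise.
\end{corollary}

Theorem~\ref{thm:main} cannot come from a bound on the tree-independence number, as all line graphs are theta-free.
Separators of bounded independence number are also insufficient far from line graphs: the layered wheels of Sintiari and Trotignon~\cite{ST} are (theta, triangle)-free and have unbounded treewidth.
We therefore use separators that may contain large independent sets but contain few vertices of the \emph{optimal} one, in the spirit of the container method of Abrishami et al.~\cite{containers}.

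Our algorithm is a dynamic program over \emph{pieces}.
A piece is a component that remains after deleting boundedly many closed neighborhoods and boundedly many sets from a precomputed family.
The key step is Lemma~\ref{lem:separation}.
For nonadjacent vertices $a,b$, it cuts the solution vertices in $N(a)$ off from $b$, using the neighborhoods of at most eight solution vertices and a set of bounded independence number.
To prove it, we make these solution vertices simplicial and apply the three-in-a-tree theorem of Chudnovsky and Seymour~\cite{CS}.
The precomputed family comes from Lemma~\ref{lem:containers}, which covers all sets of bounded independence number by polynomially many such sets.
Our recursion may have linear depth.
It is polynomial because the description of a piece can be shortened as quickly as it grows, so only polynomially many pieces are needed.

Several ingredients come from earlier work.
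The reduction from extended strip decompositions to matching is due to Chudnovsky, Pilipczuk, Pilipczuk, and Thomass\'e~\cite{CPPT}.
The combination of Gy\'arf\'as paths~\cite{Gyarfas} with three-in-a-tree was developed for long claws in~\cite{CPPT,Majewski,BMNP}.
The idea of finding two anticomplete dominating sets and separating them appears in~\cite{TI2,HS,CR}, and we treat interfaces of large independence number as in~\cite{CR}.
Our correctness proof is modeled on the cops and robber game~\cite{SeymourThomas}.

\section{Preliminaries}

\paragraph{Weights.}
We write $\w(X)=\sum_{v\in X}\w(v)$ and $V(G)=\{v_1,\ldots,v_n\}$.
After scaling, the weights are integers, written in binary.
Replace each $\w(v_i)$ by $2^n\w(v_i)+2^{i-1}$.
An optimal set for the new weights is optimal for the old ones.
Thus we may assume that \emph{distinct vertex sets have distinct weights}.

\paragraph{Graph theory.}
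For $X\subseteq V(G)$, the set $N[X]$ consists of $X$ and all vertices with a neighbor in $X$, and $N(X)=N[X]\setminus X$.
A subscript indicates the graph when it is not $G$.
We often identify an induced subgraph with its vertex set, and so speak of connected sets, components of a set, and the independence number $\alpha(X)$ of a set.
Connected sets are nonempty.
Two sets \emph{touch} if they intersect or are joined by an edge, and otherwise they are \emph{anticomplete}.
The \emph{center} of a subdivided claw is its vertex of degree three, and the \emph{legs} are the three paths left after deleting the center.

\begin{observation}\label{obs:theta}
Let $a,b$ be distinct nonadjacent vertices of a theta-free graph $G$.
There are no three pairwise anticomplete connected subsets of $V(G)\setminus\{a,b\}$ that each contain a neighbor of $a$ and a neighbor of $b$.
In particular, $\alpha(N(a)\cap N(b))\leq2$.
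\end{observation}

Indeed, shortest paths from $a$ to $b$ through three such sets would form an induced theta.

\paragraph{Brambles.}
A \emph{bramble} is a possibly empty family of connected sets that pairwise touch.
Given a bramble, a vertex set is \emph{big} if it contains a member of the bramble.
Any two big sets touch, and a big set has exactly one big component.

\paragraph{Extended strip decompositions.}
Our notation is that of~\cite{Majewski,CR}.
An \emph{extended strip decomposition} $(H,\eta)$ of $G$, or just a \emph{decomposition}, consists of a simple graph $H$, called the \emph{host}, an \emph{atom} $\eta(o)\subseteq V(G)$ for every vertex, edge, and triangle $o$ of $H$, and an \emph{interface} $\eta(e,x)\subseteq\eta(e)$ for every edge $e$ of $H$ and each end $x$ of $e$.
The following are required.
\begin{enumerate}[(E1)]
\item The atoms, some of which may be empty, partition $V(G)$.
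\item If distinct edges $e,f$ share the end $x$, then every vertex of $\eta(e,x)$ is adjacent to every vertex of $\eta(f,x)$.
\item Every other edge of $G$ between different atoms either joins $\eta(x)$ to an interface $\eta(e,x)$, or joins a triangle atom to $\eta(xy,x)\cap\eta(xy,y)$ for an edge $xy$ of that triangle.
\end{enumerate}
We write $M_x$ for the union of all interfaces at $x$.
The decomposition is \emph{rigid} if all interfaces, and all atoms of isolated vertices of $H$, are nonempty.
A vertex $z$ of $G$ is \emph{peripheral} if $M_x=\{z\}$ for a vertex $x$ of degree one in $H$.
The \emph{particles} are the following sets, indexed by the vertices $x$, the edges $xy$, and the triangles $xyz$ of $H$:
\begin{align*}
A_x&=\eta(x), & A_{xy}^{\perp}&=\eta(xy)\setminus\bigl(\eta(xy,x)\cup\eta(xy,y)\bigr),\\
A_{xyz}&=\eta(xyz), & A_{xy}^{x}&=\eta(x)\cup\bigl(\eta(xy)\setminus\eta(xy,y)\bigr),\\
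&& A_{xy}^{xy}&=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\textstyle\bigcup_{z}\eta(xyz).
\end{align*}
In the last line, $z$ ranges over the common neighbors of $x$ and $y$ in $H$.
Particles of this last kind are called \emph{full}.
The next statements are immediate from the definitions.

\begin{proposition}\label{prop:esd}
Let $(H,\eta)$ be a decomposition of $G$.
\begin{enumerate}[(1)]
\item Intersecting all atoms and interfaces with a set $U$ gives a decomposition of $G[U]$.
\item Every particle is contained in a full particle or equals $A_x$ for an isolated vertex $x$ of $H$. In the latter case $N(A_x)=\emptyset$.
\item $N(A_{xy}^{xy})\subseteq(M_x\cup M_y)\setminus\eta(xy)$. Hence $N(A_{xy}^{xy})\subseteq N[\{u,u'\}]$ for all $u\in\eta(xy,x)$ and $u'\in\eta(xy,y)$.
\end{enumerate}
\end{proposition}

We use two published results, both in the form in which they are stated in~\cite{Majewski}.

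\begin{theorem}[{Chudnovsky and Seymour~\cite[Section 6]{CS}}]\label{thm:tiat}
Given a graph $G$ and $T\subseteq V(G)$ with $|T|\geq2$, one can find in polynomial time either an induced tree containing at least three vertices of $T$, or a rigid decomposition of $G$ in which every vertex of $T$ is peripheral.
\end{theorem}

\begin{lemma}[{Chudnovsky, Pilipczuk, Pilipczuk, and Thomass\'e~\cite[Lemma 6.8 of the arXiv version]{CPPT}}]\label{lem:threepaths}
Let $(H,\eta)$ be a decomposition of $G$.
If three induced paths in $G$ are pairwise anticomplete and each has a peripheral end, then no particle touches all three.
\end{lemma}

We also need the reduction to matching from~\cite{CPPT}.
Since our partial solutions will not always be optimal, we spell it out.
An \emph{assignment} is a partial map $\sigma$ that sends vertices of $H$ to incident edges.
At $x\in V(H)$ it \emph{blocks} the set $B_x=M_x\setminus\eta(\sigma(x),x)$, where $B_x=M_x$ if $\sigma(x)$ is undefined.
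It \emph{selects} the following particles:
\begin{itemize}
\item for every edge $xy$, one of $A_{xy}^\perp$, $A_{xy}^x$, $A_{xy}^y$, $A_{xy}^{xy}$, according to which ends are mapped to $xy$;
\item $A_x$ for every $x$ at which $\sigma$ is undefined;
\item $A_{xyz}$ for every triangle such that no edge of it has its full particle selected.
\end{itemize}

\begin{lemma}\label{lem:assembly}
Let $(H,\eta)$ be a decomposition of $G$.
\begin{enumerate}[(1)]
\item For every assignment, the selected particles are pairwise anticomplete and their union is $V(G)\setminus\bigcup_xB_x$.
The neighborhood of each of them is contained in the union of at most three sets $B_x$.
\item Given a number $f(A)$ for every particle $A$, an assignment maximizing the sum of $f$ over the selected particles can be found in polynomial time.
\end{enumerate}
\end{lemma}
\begin{proof}
Each vertex atom and each triangle atom belongs to exactly one selected particle.
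The selected particle $A$ of an edge $xy$ meets $\eta(xy)$ in $\eta(xy)\setminus(B_x\cup B_y)$.
So the selected particles partition the unblocked vertices.
The particle $A$ meets $\eta(x)\cup\eta(xy,x)$ only if $\sigma(x)=xy$, and then it contains $\eta(x)$ while all other interfaces at $x$ are blocked.
It meets a triangle atom or $\eta(xy,x)\cap\eta(xy,y)$ only if it is full.
Hence $N(A)\subseteq B_x\cup B_y$ by (E2) and (E3).
If $A_x$ is selected, then $N(A_x)\subseteq M_x=B_x$.
If $A_{xyz}$ is selected, then every edge of the triangle has a blocked interface, so $N(A_{xyz})\subseteq B_x\cup B_y\cup B_z$.
This proves (1).

For (2), add to $H$ a new vertex $t_e$ adjacent to both ends of $e$, for every edge $e$.
Matchings of the new graph correspond to assignments: the edge $e=xy$ means that both ends are mapped to $e$, and the edge $xt_e$ means that only $x$ is.
Give $xt_e$ the weight $f(A_{xy}^x)-f(A_{xy}^\perp)-f(A_x)$, and give $xy$ the weight $f(A_{xy}^{xy})-f(A_{xy}^\perp)-f(A_x)-f(A_y)-\sum_zf(A_{xyz})$.
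The value of an assignment is the value of the empty assignment plus the weight of its matching.
So it suffices to compute a maximum-weight matching~\cite{Edmonds}.
\end{proof}

\section{Auxiliary tools}

Throughout this section, $G$ is a theta-free graph.

\subsection{Covering sets of small independence number}

A theta-free graph can have exponentially many maximal cliques, as the complement of a perfect matching shows.
Nevertheless, its cliques fit into polynomially many sets of bounded independence number.
Families of this kind, of quasipolynomial size and for more general graphs, were introduced in~\cite{CEL}.
Our proof adapts Farber's enumeration of maximal cliques in $C_4$-free graphs~\cite{Farber}.

\begin{lemma}\label{lem:containers}
In polynomial time one can compute a family $\cX$ of subsets of $V(G)$, each of independence number at most $36$, such that for every $k\geq1$, every set of independence number at most $k$ is contained in a union of at most $k^2$ members of $\cX$.
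\end{lemma}
\begin{proof}
For $U\subseteq V(G)$, call $q\in U$ \emph{heavy in $U$} if $\alpha(N(q)\cap U)\geq37$.

\begin{claim}\label{clm:heavy}
If $\alpha(U)\leq72$, then no three vertices that are heavy in $U$ are pairwise nonadjacent.
\end{claim}
\begin{claimproof}
Suppose that $q_1,q_2,q_3$ are such vertices, and choose independent sets $J_i\subseteq N(q_i)\cap U$ of size $37$.
For all $i\neq j$, discard from $J_i$ the neighbors of $q_j$.
By Observation~\ref{obs:theta}, there are at most $12$ discards in total.
Now the three sets are disjoint.
Each vertex of $J_i$ is nonadjacent to $q_j$, so it has at most two neighbors in $J_j$.
Thus $G[J_i\cup J_j]$ has maximum degree at most two.
By Observation~\ref{obs:theta} for $q_i$ and $q_j$, this graph has no induced matching with three edges.
The vertices of a maximal induced matching and their neighbors therefore form a vertex cover of size at most eight.
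Discarding these three covers leaves an independent subset of $U$ of size at least $111-12-24>72$, a contradiction.
\end{claimproof}

For a vertex $v$ and an independent set $J$ of size $36$ anticomplete to $v$, put $U_{v,J}=\{v\}\cup(N(v)\cap N(J))$.
Then $\alpha(U_{v,J})\leq72$ by Observation~\ref{obs:theta}.
The \emph{seeds} are the empty set and, for each $U_{v,J}$, the following sets: the set of vertices heavy in $U_{v,J}$, and the set $N[q]\cap U_{v,J}$ for each $q\in U_{v,J}$ that is not heavy.
By Claim~\ref{clm:heavy}, every seed has independence number at most $36$.
Moreover, every clique contained in some $U_{v,J}$ is contained in a seed.

For every seed $S$ and every $i\in\{0,\ldots,n\}$, start with $S$ and scan $v_{i+1},\ldots,v_n$, adding the current vertex whenever the independence number stays at most $36$.
Put the resulting set in $\cX$.
Also put $N(a)\cap N(b)$ in $\cX$ for all distinct nonadjacent $a,b$.
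All this takes polynomial time.

\begin{claim}
Every clique $Q$ is contained in a member of $\cX$.
\end{claim}
\begin{claimproof}
Let $Q_i=Q\cap\{v_1,\ldots,v_i\}$.
Choose the largest $i\in\{0,\ldots,n\}$ such that some seed $S$ contains $Q_i$, and consider the scan for $S$ and $i$.
Suppose that it rejects a vertex of $Q$, and let $v_j$ be the first one.
Let $X$ be the set built just before that moment, so $Q_{j-1}\subseteq X$.
As $v_j$ is rejected, $X$ contains an independent set $J$ of size $36$ anticomplete to $v_j$.
Since $J$ is a maximum independent set of $X$, every vertex of $X\setminus J$ has a neighbor in $J$.
The vertices of $Q_{j-1}$ are adjacent to $v_j$, so they are not in $J$.
Hence $Q_j\subseteq U_{v_j,J}$, and so $Q_j$ lies in a seed.
This contradicts the choice of $i$.
\end{claimproof}

Finally, let $\alpha(U)\leq k$ and let $J$ be a maximum independent set of $U$.
The vertices with at least two neighbors in $J$ are covered by $\binom k2$ common neighborhoods.
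For $u\in J$, the vertex $u$ and the vertices of $U$ whose only neighbor in $J$ is $u$ form a clique, by the maximality of $|J|$.
So $\binom k2+k\leq k^2$ members of $\cX$ cover $U$.
\end{proof}

\subsection{Hitting pairwise touching sets}

Apart from the explicit bound, the next lemma is a special case of a result of Hajebi and Spirkl~\cite[Lemma 6.2]{HS}.
For theta-free graphs it has a short proof.

\begin{lemma}\label{lem:hitting}
Let $\cS$ be a family of nonempty, pairwise touching vertex sets, each of size at most $r$.
Then some set $X$ with $\alpha(X)\leq8r^6$ intersects every member of $\cS$.
\end{lemma}
\begin{proof}
Assume $\cS\neq\emptyset$ and put $k=2r^2$.
We first show that for any probability distribution on $\cS$, some set of independence number at most $k^2$ meets a random member $S$ with probability at least $1/(2r)$.

Call a vertex $v$ \emph{popular} if $\Pr[N[v]\cap S\neq\emptyset]\geq1/r$.
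Every member of $\cS$ touches all members, so it contains a popular vertex.
Thus we are done unless there is an independent set $J$ of $k$ popular vertices.
In that case let $\xi$ count the vertices $u\in J$ with $N[u]\cap S\neq\emptyset$.
We have $2r\leq\mathbb{E}[\xi]\leq r+k\Pr[\xi>r]$, so $\Pr[\xi>r]\geq1/(2r)$.
If $\xi>r$, then $S$ contains a common neighbor of two vertices of $J$.
By Observation~\ref{obs:theta}, the set of all such common neighbors has independence number at most $2\binom k2\leq k^2$, as required.

By the minimax theorem, there is a random set $R$, always with $\alpha(R)\leq k^2$, that meets each member of $\cS$ with probability at least $1/(2r)$.
Let $X=\{v\mid\Pr[v\in R]\geq1/k\}$.
Then $X$ meets every member of $\cS$.
Every independent $I\subseteq X$ satisfies $|I|/k\leq\mathbb{E}|I\cap R|\leq k^2$, so $\alpha(X)\leq k^3=8r^6$.
\end{proof}

\subsection{Obtaining a decomposition with no big particle}

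The following is an analogue, for thetas and brambles, of a theorem of Bourneuf, Masa\v{r}\'ikov\'a, Nadara, and Pilipczuk~\cite{BMNP} on long claws and weights.
Note that the algorithm is not given the bramble.
Put $\beta=108$.

\begin{lemma}\label{lem:bramble}
In polynomial time one can compute a list $\cL(G)$ of pairs $(Y,(H,\eta))$, where $|Y|\leq\beta$ and $(H,\eta)$ is a decomposition of $G-N[Y]$, with the following property.
For every bramble in $G$, the decomposition in some pair has no big particle.
\end{lemma}
\begin{proof}
For vertices $u,v$ in a common component $C_0$ of $G$, we define a path $P_{u,v}=p_1p_2\ldots$ with $p_1=u$, following Gy\'arf\'as~\cite{Gyarfas}.
Once $p_1,\ldots,p_i$ are chosen, stop if $v\in N[\{p_1,\ldots,p_i\}]$.
Otherwise, let $C_i$ be the component of $G-N[\{p_1,\ldots,p_i\}]$ containing $v$, and let $p_{i+1}$ be the vertex of least index in $C_{i-1}\cap N(p_i)$ that has a neighbor in $C_i$.
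It exists because $C_{i-1}$ is connected and meets $N[p_i]$, and $C_i$ is a component of $C_{i-1}\setminus N[p_i]$.
As $p_{i+1}\in C_{i-1}$, the path is induced.

A \emph{test} is a pair $(L,T)$ of vertex sets such that $|T|=3$, and $L$ either has four vertices or is a union of three subpaths of some $P_{u,v}$.
For each test, apply Theorem~\ref{thm:tiat} to $T$ in the graph
\[
G_{L,T}=G-(N[L]\setminus T).
\]
Suppose that it returns a decomposition.
For every $Y$ with $|Y|\leq\beta$, restrict this decomposition to the union of those components of $G-N[Y]$ that lie in $G_{L,T}$.
Make each other component of $G-N[Y]$ the atom of a new isolated host vertex, and add the result, paired with $Y$, to $\cL(G)$.
For every such $Y$, add also the decomposition whose host is edgeless and whose atoms are the components of $G-N[Y]$.
The list is computed in polynomial time.

Fix a bramble, and suppose that every listed decomposition has a big particle.
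For $Y\subseteq V(G)$, let $B(Y)$ be the big component of $G-N[Y]$, or the empty set if there is none.
Then $B(Y)\neq\emptyset$ whenever $|Y|\leq\beta$, and $B(Y')\subseteq B(Y)$ whenever $Y\subseteq Y'$.
Define the \emph{rank} of a set $L$ as
\[
\rho(L)=\min\{|Y|\mid B(Y)\text{ is anticomplete to }L\}.
\]
The rank is monotone and subadditive, and $\rho(L)\leq|L|$.

\begin{claim}\label{clm:test}
Let $(L,T)$ be a test such that $\rho(L)\leq\beta$ and no induced tree in $G_{L,T}$ contains $T$.
Let $F_1,F_2,F_3$ be pairwise anticomplete induced paths in $G_{L,T}$, each with an end in $T$.
Then $\rho(F_i)\leq\rho(L)+2$ for some $i$.
\end{claim}
\begin{claimproof}
Write $G^*=G_{L,T}$, and let $(H,\eta)$ be the rigid decomposition found for this test.
Choose $Y$ of size $\rho(L)$ with $B(Y)$ anticomplete to $L$, so $B(Y)\subseteq V(G^*)$.
The listed decomposition derived from $(H,\eta)$ and $Y$ has a big particle.
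Every member of the bramble in $G-N[Y]$ lies in $B(Y)$, so $(H,\eta)$ itself has a big particle $A$.
By Proposition~\ref{prop:esd} and rigidity, we can choose $A$ so that $N_{G^*}(A)\subseteq N[Y']$ for a set $Y'$ of at most two vertices.
If $B(Y\cup Y')$ is nonempty, then it is a connected subset of $V(G^*)\setminus N_{G^*}(A)$ that touches $A$.
So in any case $B(Y\cup Y')\subseteq A$.
By Lemma~\ref{lem:threepaths}, some $F_i$ is anticomplete to $A$, and hence to $B(Y\cup Y')$.
\end{claimproof}

\begin{claim}\label{clm:legs}
Every induced subdivided claw in $G$ has a leg of rank at most $7$.
\end{claim}
\begin{claimproof}
We may assume that every leg has at least two vertices.
Let $a$ be the center, and let $x_i,z_i$ be the first two vertices of the $i$th leg.
Put $L=\{a,x_1,x_2,x_3\}$ and $T=\{z_1,z_2,z_3\}$.
Suppose that an induced tree $R$ in $G_{L,T}$ contains $T$.
Then $R\cup\{x_1,x_2,x_3\}$ is an induced tree with leaves $x_1,x_2,x_3$ and possibly others.
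The minimal subtree containing these three leaves forms an induced theta with $a$, which is impossible.
So Claim~\ref{clm:test} applies to the legs with the vertices $x_i$ removed.
One of these paths has rank at most $6$, and its leg has rank at most $7$.
\end{claimproof}

Pick $u\in B(\emptyset)$ and run the above path construction with $C_i=B(\{p_1,\ldots,p_i\})$ until this set becomes empty, say at step $j$.
For $v\in C_{j-1}$, the path $P=P_{u,v}$ begins with $p_1,\ldots,p_j$.
Thus $G-N[P]$ is not big.
So $P$ touches every nonempty $B(Y)$, and $\rho(P)>\beta$.

Adding a vertex to a set increases its rank by at most one.
Hence we can greedily cut from $P$ consecutive subpaths
\[
L_1,\ F_1,\ \{s_1\},\ L_2,\ F_2,\ \{s_2\},\ L_3,\ F_3
\]
with $\rho(L_i)=8$ and $\rho(F_i)=27$.
By subadditivity we do not run out of vertices, as $3\cdot(8+27)+2\leq\beta$.
Let $L=L_1\cup L_2\cup L_3$, and let $T$ consist of the first vertices of $F_1,F_2,F_3$.
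The paths $F_i$ are pairwise anticomplete and lie in $G_{L,T}$.

If an induced tree $R$ in $G_{L,T}$ contains $T$, then $R\cup L$ is an induced tree in which each $L_i$ is a pendant path.
It contains a subdivided claw whose legs include $L_1$, $L_2$, and $L_3$, contradicting Claim~\ref{clm:legs}.
So there is no such tree.
Claim~\ref{clm:test} now gives $\rho(F_i)\leq24+2$ for some $i$, a contradiction.
\end{proof}

\subsection{Cutting off the independent neighbors of a vertex}

We come to the main structural lemma.
In its application, $T$ will be the set of solution vertices adjacent to $a$.

\begin{lemma}\label{lem:separation}
Let $a,b$ be distinct nonadjacent vertices of $G$, and let $T\subseteq N(a)$ be independent.
There are $W\subseteq T$ with $|W|\leq8$ and $X\subseteq V(G)$ with $\alpha(X)\leq8$ such that every path from $T$ to $b$ in $G-(N[a]\setminus T)$ has a vertex other than $b$ in $X\cup N[W]$.
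\end{lemma}
\begin{proof}
If $|T|\leq2$, take $W=T$.
Otherwise, let $G^+$ be obtained from $G-(N[a]\setminus T)$ by turning the neighborhood of each $t\in T$ into a clique.
We call the added edges \emph{artificial}.
Since $T$ is independent, no artificial edge has an end in $T$.

\begin{claim}
No induced tree in $G^+$ contains three vertices of $T$.
\end{claim}
\begin{claimproof}
Suppose otherwise, and take such a tree $R$ with as few artificial edges as possible.
Every vertex of $T$ in $R$ is a leaf, because its neighborhood in $G^+$ is a clique.
Suppose that $R$ has an artificial edge $uv$, with $u,v\in N(t)$ for some $t\in T$.
As $R$ has no triangle, $t\notin R$ and $t$ has no other neighbors in $R$.
One of the two trees obtained by deleting the edge $uv$ from $R$ contains at least two vertices of $T$.
Adding $t$ to it gives an induced tree with at least three vertices of $T$ and fewer artificial edges, a contradiction.

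So $R$ is an induced tree in $G$.
The minimal subtree containing three given vertices of $T$ is a subdivided claw that meets $N[a]$ exactly in its leaves.
With $a$ it forms an induced theta.
\end{claimproof}

By Theorem~\ref{thm:tiat}, the graph $G^+$ has a decomposition $(H,\eta)$ in which all vertices of $T$ are peripheral.
Call a set \emph{cheap} if it has independence number at most two in $G$, or is contained in $N(t)$ for some $t\in T$.

\begin{claim}\label{clm:cheap}
Every non-isolated $x\in V(H)$ has an incident edge $e_x$ such that $C_x=M_x\setminus\eta(e_x,x)$ is cheap.
\end{claim}
\begin{claimproof}
If some interface $\eta(e,x)$ contains a vertex $t\in T$, take $e_x=e$.
Then $C_x\subseteq N(t)$ by (E2).

Assume now that $M_x\cap T=\emptyset$.
We show that no edge between distinct interfaces at $x$ is artificial.
Suppose that $u\in\eta(e,x)$ and $v\in\eta(f,x)$, where $e\neq f$, have a common neighbor $t\in T$.
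As $t$ is peripheral, it lies in $\eta(g)$ for an edge $g=yz$ with $y$ of degree one.
Therefore $t$ can have a neighbor in the atom of an edge $g'\neq g$ only if $z$ is an end of $g'$ and $t\in M_z$.
It follows that $z$ is an end of both $e$ and $f$, and that $t\in M_z$, since one of $e,f$ differs from $g$.
As $H$ is simple, $z=x$, a contradiction.

Hence distinct interfaces at $x$ are completely joined in $G$.
If one of them contains two vertices nonadjacent in $G$, let $e_x$ be its edge.
Then $\alpha(C_x)\leq2$ by Observation~\ref{obs:theta}.
Otherwise $M_x$ is a clique of $G$, and any choice of $e_x$ works.
\end{claimproof}

For an edge $e=xy$ of $H$, put $Z_e=C_x\cup C_y\cup(T\cap\eta(e))$.
We have $|T\cap\eta(e)|\leq2$, as the vertices of $T$ are peripheral.

\begin{claim}\label{clm:entry}
For every non-isolated $x\in V(H)$, every path in $G^+$ from $T$ to $M_x$ meets $Z_{e_x}$.
\end{claim}
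\begin{claimproof}
Write $e=e_x$.
Since $M_x\subseteq C_x\cup\eta(e)$, we may assume that the path meets $\eta(e)$ and does not start there.
Let $v$ be its first vertex in $\eta(e)$.
The path starts in an edge atom, so there is a last vertex $u$ before $v$ that lies in an edge atom, say $\eta(f)$.
By (E3), the vertices between $u$ and $v$, if any, all lie in a single vertex atom or triangle atom.
In each case, $e$ and $f$ have a common end $y$ with $u\in\eta(f,y)$ and $v\in\eta(e,y)$.
One of $e,f$ differs from $e_y$, so $u$ or $v$ belongs to $C_y\subseteq Z_e$.
\end{claimproof}

If $b$ lies in the atom of an isolated host vertex, then there is no path from $T$ to $b$ and nothing to prove.
Otherwise $b$ lies in a full particle $A=A_{xy}^{xy}$.
Let $P$ be a path from $T$ to $b$ in $G^+$.
If $P$ starts in $A$, then its first vertex is a peripheral vertex of $\eta(xy)$, and so lies in $M_x\cup M_y$.
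If not, then $P$ meets $N_{G^+}(A)\subseteq M_x\cup M_y$.
In both cases $P-b$ contains a path from $T$ to $M_x\cup M_y$, so by Claim~\ref{clm:entry} it meets $Z_{e_x}\cup Z_{e_y}$.
This set is a union of at most four cheap sets and at most four vertices of $T$.
So it is contained in a set $X\cup N[W]$ of the required form.
\end{proof}

\subsection{Sets attached to two neighborhoods}

The last tool will let us remove neighborhoods from the description of a piece.
Put $p=2000$.
A connected set $F$ \emph{needs} a vertex $y$ if $F$ is anticomplete to $y$ and $\alpha(N(F)\cap N(y))\geq p$.

\begin{lemma}\label{lem:needs}
For distinct nonadjacent vertices $y,y'$, there are at most $p$ pairwise anticomplete connected sets that need both $y$ and $y'$.
\end{lemma}
\begin{proof}
We use a standard count.
Consider a relation between two sets of size $p$, in which any two elements of the first set have at most two common partners.
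If $d$ is the average number of partners of an element of the second set, then $p\binom d2\leq2\binom p2$ by convexity.
So a uniformly random pair is related with probability $d/p\leq(1+\sqrt{2p})/p<1/30$.

Suppose that pairwise anticomplete connected sets $F_0,\ldots,F_p$ all need $y$ and $y'$.
For each $i$, fix independent sets $J_i\subseteq N(F_i)\cap N(y)$ and $J_i'\subseteq N(F_i)\cap N(y')$ of size $p$.
Choose three distinct indices uniformly at random.
For each chosen index $i$, pick $z_i\in J_i$ and $z_i'\in J_i'$ uniformly and independently.

The three connected sets $F_i\cup\{z_i,z_i'\}$ avoid $y$ and $y'$ and contain neighbors of both.
No vertex $z_i$ or $z_i'$ lies in any $F_j$.
So the three sets are pairwise anticomplete unless one of the following holds for distinct chosen indices $i,j$:
\begin{itemize}
\item $z_i$ or $z_i'$ has a neighbor in $F_j$ ($12$ events); or
\item one of $z_i,z_i'$ is adjacent to one of $z_j,z_j'$ ($12$ events).
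\end{itemize}
By Observation~\ref{obs:theta}, two vertices of $J_i$ both have neighbors in at most two of the $p$ sets $F_j$ with $j\neq i$.
They also have at most two common neighbors in any $J_j$ or $J_j'$.
The same holds for $J_i'$.
By the count above, each of the $24$ events has probability less than $1/30$.
Hence for some choice none of them occurs, contradicting Observation~\ref{obs:theta} for $y$ and $y'$.
\end{proof}

\section{Excluding thetas}

In this section we prove Theorem~\ref{thm:main}.
Fix a theta-free graph $G$ with weights $\w$, and the family $\cX$ from Lemma~\ref{lem:containers}.
The algorithm has a parameter $m$, an absolute constant chosen in Section~\ref{sec:proof}.
No other constant below depends on $m$.

\subsection{Pieces and the table}\label{sec:algorithm}

An \emph{$\ell$-cut} is a set $Z$ together with a representation $Z=X\cup N[Y]$, where $X$ is a union of at most $\ell$ members of $\cX$ and $|Y|\leq\ell$.
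The vertices of $Y$ are the \emph{centers} of the cut.
Note that $\alpha(X)\leq36\ell$.
An \emph{$\ell$-piece} is a component of $G-Z$ for an $\ell$-cut $Z$, and a \emph{piece} is an $m$-piece.
If $D$ is an $\ell$-piece and $Z$ is an $\ell'$-cut, then every component of $D\setminus Z$ is an $(\ell+\ell')$-piece.

Let $\cD$ consist of all decompositions that occur in the lists $\cL(G-Z)$ of Lemma~\ref{lem:bramble}, where $Z$ ranges over all $m$-cuts.
The algorithm goes through the pieces in order of nondecreasing size.
For each piece $D$ it computes an independent set $\Tab[D]\subseteq D$.

To describe one step, let $U\subseteq V(G)$.
Take an $m$-cut $Z$ and an independent set $W\subseteq U$ with $|W|\leq m$ and $N[W]\subseteq Z$.
The \emph{draft for $U$} given by $Z$ and $W$ is
\[
W\cup\bigcup_F\Tab[F],
\]
where $F$ ranges over those components of $U\setminus Z$ that are pieces and have already been processed.
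Every draft is an independent subset of $U$.
We let $\Tab[D]$ be the heaviest of the following \emph{candidates}.
\begin{enumerate}
\item For any two drafts $I,I'$ for $D$, possibly equal, take the maximum-weight independent set of the bipartite graph $G[I\cup I']$.
\item For each $(H,\eta)\in\cD$ that decomposes a graph containing $D$, let $I_A$ be the heaviest draft for $A\cap D$, for each particle $A$.
Apply Lemma~\ref{lem:assembly} with $f(A)=\w(I_A)$, and take the union of the sets $I_A$ over the selected particles.
\end{enumerate}
All candidates are independent subsets of $D$.
The components of $G$ are $0$-pieces, and the algorithm returns the union of their table entries.

There are polynomially many $m$-cuts, pieces, decompositions in $\cD$, and drafts for any one set.
Each candidate is found by a minimum cut or a matching computation.
So the running time is polynomial, and it remains to prove correctness.

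\subsection{Shrinking a bad piece}

Let $K$ be the unique maximum-weight independent set of $G$.
A set $D$ is \emph{closed} if $N(D)\cap K=\emptyset$.
In that case $K\cap D$ is the unique maximum-weight independent set of $G[D]$, since it can be exchanged in $K$ for any other independent subset of $D$.
A piece $D$ is \emph{bad} if it is closed and $\Tab[D]\neq K\cap D$.
Then every candidate for $D$ is lighter than $K\cap D$.
We will repeatedly use the following fact.
If $D$ is bad and $F\subseteq D$ is a closed piece that is not bad, then $F$ was processed before $D$, and $\Tab[F]=K\cap F$.

A cut $Z=X\cup N[W]$ is \emph{safe} if $K\cap X\subseteq W\subseteq K$.
Then $K\cap Z=W$, and all neighbors of these vertices lie in $Z$.
Hence, if $D$ is closed, so are $D\setminus Z$ and its components.
Put $\kappa(k)=37k^2$.
By Lemma~\ref{lem:containers}, for $k\geq1$ we have the following.
\begin{equation}\label{eq:safe}
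\text{If $\alpha(X_0)\leq k$, $W_0\subseteq K$, and $|W_0|\leq k$, then $X_0\cup N[W_0]$ lies in a safe $\kappa(k)$-cut.}
\end{equation}
Indeed, cover $X_0$ by a union $X$ of at most $k^2$ members of $\cX$, and take $W=W_0\cup(K\cap X)$.

We now give three ways to pass from a bad piece to a bad piece inside it, possibly the same one.
Put $c_1=\kappa(18)+1$.

\begin{lemma}\label{lem:move1}
Let $D$ be a bad piece, and let $Z$ be a safe $m$-cut such that all components of $D\setminus Z$ are pieces.
Then one of them is bad.
\end{lemma}
\begin{proof}
Otherwise, the draft for $D$ given by $Z$ and $K\cap Z\cap D$ equals $K\cap D$.
So some candidate has weight at least $\w(K\cap D)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:move2}
Let $D$ be a bad $\ell$-piece with $\ell+c_1\leq m$, and let $a,b$ be distinct nonadjacent vertices.
There are a safe $(c_1-1)$-cut $Z$ and a vertex $v\in\{a,b\}$ such that some component of $D\setminus(Z\cup N[v])$ is bad.
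\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:separation} to $a,b$ with $T=K\cap N(a)$, and to $b,a$ with $T=K\cap N(b)$.
By~\eqref{eq:safe} with $k=18$, some safe $(c_1-1)$-cut $Z$ contains both resulting sets $X\cup N[W]$, as well as $N(a)\cap N(b)$.
The set $U=D\setminus Z$ is closed and avoids $N[a]\cap N[b]$.
Call a set \emph{relevant} if it is
\begin{enumerate}[(i)]
\item a component of $U\setminus N[a]$ that meets $N[b]$;
\item a component of $U\setminus N[b]$ that meets $N[a]$; or
\item a component of $U$ that avoids $N[a]\cup N[b]$.
\end{enumerate}
Each relevant set is a component of $D\setminus(Z\cup N[a])$ or of $D\setminus(Z\cup N[b])$, and so it is a piece.

The relevant sets cover $U$.
Indeed, let $u\in U$ lie in no set of type (iii), and take a shortest path in $U$ from $u$ to $N[a]\cup N[b]$.
This path meets exactly one of $N[a]$ and $N[b]$, so it lies in a set of type (i) or (ii).

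Every relevant set $F$ is closed.
This is clear for type (iii), so by symmetry let $F$ be of type (i), and suppose that $t\in K\cap N(F)$.
As $U$ is closed, $t\in U$, and hence $t\in N[a]$.
Also $t\neq a$, because $F$ avoids $N(a)$.
So $t\in K\cap N(a)$.
The connected set $F\cup\{t,b\}$ contains a path from $t$ to $b$ that meets $N[a]$ only in $t$.
All vertices of this path other than $b$ lie outside $Z$, contradicting the choice of $Z$.

Suppose that no relevant set is bad, and put $W=K\cap Z\cap D$.
Consider the two drafts for $D$ given by $W$ with the cuts $Z\cup N[a]$ and $Z\cup N[b]$.
Their union contains $K\cap D$.
So some candidate has weight at least $\w(K\cap D)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:move3}
Let $D$ be a bad $\ell$-piece with $\ell+c_1\leq m$, and let $(H,\eta)\in\cD$ decompose a graph $G^*$ containing $D$.
There are a particle $A$ and a safe $c_1$-cut $Z\supseteq N_{G^*}(A)$ such that some component of $D\setminus Z$ is bad and contained in $A$.
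\end{lemma}
\begin{proof}
We define an assignment $\sigma$ at every non-isolated $x\in V(H)$.
If $K$ meets $M_x$, then by (E2) it meets exactly one interface at $x$, and we let $\sigma(x)$ be the corresponding edge.
Then $B_x$ lies in the neighborhood of a vertex of $K$.
If $K$ avoids $M_x$, let $\sigma(x)$ be an edge whose interface at $x$ contains two nonadjacent vertices, or any incident edge if there is none.
Then $\alpha(B_x)\leq2$, by Observation~\ref{obs:theta} or because $M_x$ is a clique.
In both cases $B_x\cap K=\emptyset$, so the selected particles cover $K\cap D$.

By Lemma~\ref{lem:assembly} and~\eqref{eq:safe} with $k=6$, every selected particle $A$ has a safe $c_1$-cut $Z_A\supseteq N_{G^*}(A)$.
The components of $(A\cap D)\setminus Z_A$ are components of $D\setminus Z_A$, and so they are closed pieces.
Suppose that none of them is bad, for any selected $A$.
Then $K\cap A\cap D$ is the draft for $A\cap D$ given by $Z_A$ and $K\cap Z_A\cap A\cap D$.
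Hence the candidate obtained from $(H,\eta)$ has weight at least $\w(K\cap D)$, a contradiction.
\end{proof}

\subsection{Leaving a bramble}

The next lemma combines the three operations.
Define
\[
h=(8\beta^6)^2,\qquad c=\kappa(72h)+(\beta^2+1)c_1.
\]

\begin{lemma}\label{lem:step}
Let $D$ be a bad $\ell$-piece and let $Y$ be anticomplete to $D$, where $\max(\ell,|Y|)+c\leq m$.
Let $\cB$ be a bramble in $G'=G-N[Y]$.
There are a $c$-cut $Z=X\cup N[Y']$ and a bad component $F$ of $D\setminus Z$ such that
\begin{enumerate}[(1)]
\item $Y'\setminus K\subseteq V(G')$; and
\item the component of $G'-Z$ containing $F$ is not big.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a set $Y_0\subseteq V(G')$ with $|Y_0|\leq\beta$ \emph{useful} if, for some union $X_0$ of at most $h$ members of $\cX$, the family $\cD$ contains a decomposition of $G'-(X_0\cup N[Y_0])$ with no big particle.

\begin{claim}
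There are anticomplete useful sets $Y_1$ and $Y_2$.
\end{claim}
\begin{claimproof}
If the empty set is useful, take it twice.
Otherwise, suppose that the useful sets pairwise touch.
By Lemmas~\ref{lem:hitting} and~\ref{lem:containers}, some union $X_0$ of at most $h$ members of $\cX$ meets all of them.
As $X_0\cup N[Y]$ is an $m$-cut, $\cD$ contains all decompositions from $\cL(G'-X_0)$.
Apply Lemma~\ref{lem:bramble} to $G'-X_0$ and the members of $\cB$ that avoid $X_0$.
We obtain a useful set disjoint from $X_0$, a contradiction.
\end{claimproof}

Let $X_1$ and $X_2$ witness that $Y_1$ and $Y_2$ are useful.
We apply a sequence of cuts, each time replacing the current bad piece by a bad component of what remains of it.
First apply Lemma~\ref{lem:move1} with a safe $\kappa(72h)$-cut containing $X_1\cup X_2$.
Then apply Lemma~\ref{lem:move2} to each pair $(a,b)\in Y_1\times Y_2$ in turn.
One vertex of each pair is used as a center, so all vertices of $Y_1$ or all vertices of $Y_2$ are used.
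By symmetry, assume the former.
The current piece now lies in $G^*=G'-(X_1\cup N[Y_1])$.
Finally, apply Lemma~\ref{lem:move3} to a decomposition of $G^*$ from $\cD$ with no big particle.
This gives a bad piece $F$ inside a particle $A$.

Let $Z$ be the union of all cuts used.
It is a $c$-cut, so all the applications were within the bound $m$.
The set $F$ is a component of $D\setminus Z$.
Every center of $Z$ outside $K$ belongs to $Y_1\cup Y_2$, which proves (1).
Since $Z$ contains $X_1\cup N[Y_1]$ and $N_{G^*}(A)$, the component of $G'-Z$ containing $F$ lies in $A$.
This proves (2).
\end{proof}

\subsection{Shortening the description of a piece}

An \emph{anchor set} for a piece $D$ is a set $Y$ anticomplete to $D$ such that every component of $Y\setminus K$ has at most $c$ vertices.
Define
\[
\cost(D,Y)=(p+1)|Y|+\alpha\bigl(N(D)\setminus N[Y]\bigr).
\]
If $F$ is a component of $D\setminus Z$ for a $k$-cut $Z=X\cup N[Y']$, then
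\begin{equation}\label{eq:boundary}
N(F)\setminus N[Y\cup Y']\subseteq X\cup\bigl(N(D)\setminus N[Y]\bigr),
\end{equation}
and therefore
\begin{equation}\label{eq:growth}
\cost(F,Y\cup Y')\leq\cost(D,Y)+(p+37)k.
\end{equation}
Suppose that $Z$ and $F$ come from Lemma~\ref{lem:step}, applied with an anchor set $Y$.
Then $Y'\setminus K$ has at most $c$ vertices and is anticomplete to $Y$.
So $Y\cup Y'$ is an anchor set for $F$.
Put
\[
\delta=(p+37)c,\qquad \Phi_0=2\delta+8p\delta(c+1)(p+1).
\]

\begin{lemma}\label{lem:reduce}
Let $D$ be a bad $\ell$-piece with an anchor set $Y$.
Assume that $\cost(D,Y)>\Phi_0$ and $\max(\ell,\cost(D,Y))+4pc\leq m$.
Then some bad $(\ell+4pc)$-piece $F\subseteq D$ has an anchor set $Y^*$ with $\cost(F,Y^*)<\cost(D,Y)$.
\end{lemma}
\begin{proof}
Let $R=N(D)\setminus N[Y]$.
By the choice of $\Phi_0$, one of the following two cases holds.

\medskip\noindent\textbf{Case 1: $\alpha(R)>2\delta$.}
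The connected sets $B$ in $G'=G-N[Y]$ with $\alpha(B\cap R)>\alpha(R)/2$ form a bramble, since two anticomplete ones would give too large an independent set in $R$.
Apply Lemma~\ref{lem:step} to obtain $Z=X\cup N[Y']$ and $F$.
Let $\widehat F$ be the component of $G'-Z$ containing $F$, so $\alpha(\widehat F\cap R)\leq\alpha(R)/2$.
Every vertex of $N(F)$ outside $N[Y]\cup Z$ lies in $\widehat F$, and by~\eqref{eq:boundary} it also lies in $R$.
Hence, for $Y^*=Y\cup Y'$,
\[
\cost(F,Y^*)\leq(p+1)(|Y|+c)+36c+\frac{\alpha(R)}2=\cost(D,Y)+\delta-\frac{\alpha(R)}2<\cost(D,Y).
\]

\medskip\noindent\textbf{Case 2: $|Y|>8p\delta(c+1)$.}
The graph $G[Y]$ is $(c+1)$-colorable, so it has an independent set $J$ with $|J|>8p\delta$.
Call a connected subset of $D$ \emph{demanding} if it needs more than half of the vertices of $J$.
For $U\subseteq D$, let $\nu(U)$ be the maximum number of pairwise anticomplete demanding subsets of $U$.
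A demanding set needs both vertices of at least $\frac14\binom{|J|}2$ pairs from $J$.
By Lemma~\ref{lem:needs} and double counting, $\nu(D)\leq4p$.

Starting from $(D,Y)$, repeat the following step as long as the current bad piece $D'$ satisfies $\nu(D')\geq1$.
The connected sets $B\subseteq D'$ with $\nu(B)=\nu(D')$ form a bramble.
Apply Lemma~\ref{lem:step} with this bramble and the current anchor set.
Pass to the resulting bad piece, and add the centers of the cut to the anchor set.
The new piece is not a member of the bramble, so $\nu$ decreases.

After at most $4p$ steps, we reach a bad $(\ell+4pc)$-piece $F$ with $\nu(F)=0$ and an anchor set $\widetilde Y\supseteq Y$.
By~\eqref{eq:growth}, $\cost(F,\widetilde Y)\leq\cost(D,Y)+4p\delta$.
As $F$ is not demanding, the set $J'$ of vertices of $J$ that $F$ does not need has size at least $|J|/2>4p\delta$.
Let $Y^*=\widetilde Y\setminus J'$, which is again an anchor set.
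Then
\[
N(F)\setminus N[Y^*]\subseteq\bigl(N(F)\setminus N[\widetilde Y]\bigr)\cup\bigcup_{y\in J'}\bigl(N(F)\cap N(y)\bigr).
\]
Thus each vertex of $J'$ saves $p+1$ in the first term of the cost and adds less than $p$ to the second.
We conclude that $\cost(F,Y^*)\leq\cost(F,\widetilde Y)-|J'|<\cost(D,Y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Define
\[
k_0=\kappa(\Phi_0+1),\qquad\Phi_1=\Phi_0+(p+37)k_0,\qquad m=\Phi_1+4pc(\Phi_1+1).
\]
The algorithm of Section~\ref{sec:algorithm} runs in polynomial time.
The components of $G$ are closed pieces, so it returns $K$ unless one of them is bad.
Suppose that one is.
Its empty anchor set has cost $0$.
Hence we can choose an inclusion-wise minimal bad piece $D$ among those that have an anchor set $Y$ with $\cost(D,Y)\leq\Phi_0$.

Pick $v\in D$.
By~\eqref{eq:safe}, some safe $k_0$-cut $Z=X\cup N[W]$ contains $\{v\}\cup(N(D)\setminus N[Y])$.
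The set $Z\cup N[Y]$ contains $N(D)$, and $N[Y]$ avoids $D$.
So every component of $D\setminus Z$ is a component of $G-(Z\cup N[Y])$.
It is therefore a $(k_0+\Phi_0)$-piece, and in particular a $\Phi_1$-piece, regardless of how long the description of $D$ was.
By Lemma~\ref{lem:move1}, one such component $D_1$ is bad.
Since $W\subseteq K$, the set $Y\cup W$ is an anchor set for $D_1$, and by~\eqref{eq:growth} its cost is at most $\Phi_1$.

Starting from $D_1$, apply Lemma~\ref{lem:reduce} for as long as the cost exceeds $\Phi_0$.
The cost is a nonnegative integer and decreases each time, so there are at most $\Phi_1$ applications.
By the choice of $m$, the hypothesis of the lemma holds in each of them.
We end with a bad piece contained in $D_1\subseteq D\setminus\{v\}$ that has an anchor set of cost at most $\Phi_0$.
This contradicts the minimality of $D$ and completes the proof.\qed

\section{Conclusion}

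Theorem~\ref{thm:main} and the theorem of Chudnovsky and Rz\k{a}\.zewski~\cite{CR} concern incomparable classes: trees can contain arbitrarily long claws, while $K_{2,3}$ is a theta with no long claw.
Both classes exclude a biclique, and both exclude thetas whose three paths are all long, when the forbidden graph in~\cite{CR} is a single subdivided claw.
This suggests a common generalization.

\begin{problem}
Fix $s$ and $t$.
Is \MWIS polynomial-time solvable in $K_{s,s}$-free graphs with no induced theta whose three paths all have length at least $t$?
\end{problem}

The main obstacle for our method is Lemma~\ref{lem:separation}.
Its proof gives no control over the lengths of the paths in the theta it finds.

The exponent of our running time is an absolute constant, but a very large one, and we made no attempt to reduce it.
A practical algorithm would probably require a different approach.

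\begin{problem}
Can \MWIS in theta-free graphs be solved in time $n^{C}$ for a small constant $C$, for instance by an augmentation algorithm extending the one for claw-free graphs?
\end{problem}

\end{document}
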